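# On the Singularities of the Base of a Mori Fibre Space with Smooth Total Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in every dimension that the base of a Mori fibre space is terminal if the total space is smooth, or more generally a terminal local complete intersection. This follows from a sharp inequality between discrepancies. If the total space is a smooth projective fourfold, the base has only ordinary double points.

## 0. Introduction

Mori's classification [Mo] shows that an extremal contraction of fibre type from a smooth threefold has a smooth base. Cutkosky [Cu] extended this to Gorenstein terminal threefolds. From dimension 4 on the base can be singular, and the problem is to decide how singular. In particular one wants to know whether it remains terminal. Three kinds of results are known.

First, there are bounds for arbitrary total spaces. The base of a terminal threefold is at worst Du Val, by Mori and Prokhorov [MP]. Birkar [Bi] proved the conjecture of McKernan and Shokurov that the singularities of the base are bounded in terms of those of the total space, and Han, Jiang and Luo [HJL] found the optimal bound for conic fibrations with canonical singularities. In this generality the base can be much worse than the total space [AB].

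Secondly, if the total space is smooth, the base is factorial with rational singularities, hence canonical. It is smooth if it is a surface [AW1, 1.2 and 1.4]. The conjecture of Andreatta and Wiśniewski on the smoothness of the base of an equidimensional contraction [AW1, 1.5] was recently proved in [L]. Where the fibre dimension jumps, "canonical" is, to our knowledge, the best general result so far.

Thirdly, the two-dimensional fibres of a contraction from a smooth fourfold to a threefold were listed by Kachi [Kac] and by Andreatta and Wiśniewski [AW2]. Their work and that of Wu and Zhang [WZ] determines the singularity of the base for all but two types of fibre.

We show that the base is terminal in all dimensions, and that its minimal log discrepancies are at least those of the total space. We also settle the two remaining cases in dimension 4. Below, $A_X(E)$ denotes the log discrepancy of a divisor $E$ over $X$.

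**Main Theorem.** *Let $f\colon X\to Y$ be a projective surjective morphism of normal complex varieties whose general fibres are rationally connected. Assume that $X$ is a local complete intersection.*

1. *If $Y$ has canonical singularities, then for every prime divisor $E$ over $Y$ there is a prime divisor $E'$ over $X$ such that*
$$\operatorname{ord}_{E'}|_{\mathbb C(Y)}=\operatorname{ord}_E\qquad\text{and}\qquad A_X(E')\le A_Y(E).$$

2. *If $f$ is a Mori fibre space, then $Y$ is factorial and terminal, and*
$$\operatorname{mld}(W;Y)\ge \operatorname{mld}(f^{-1}(W);X)$$
*for every nonempty closed $W\subsetneq Y$. In particular, if $X$ is smooth, then $\operatorname{mld}(W;Y)\ge\operatorname{codim}_Xf^{-1}(W)$.*

3. *If $f$ is a Mori fibre space from a smooth projective fourfold to a threefold, then the singular points of $Y$ are ordinary double points. They are exactly the points whose reduced fibre consists of two planes meeting at a point.*

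The proof of (1) is a dimension count for jets. On a singular $Y$, ordinary jets compute Mather discrepancies, which are too large for our purpose. We therefore let the scheme $\operatorname{Spec}\mathbb C[t]/(t^d)$ break into pieces that follow the ramification divisor of a projection $Y\to\mathbb A^m$. The device of letting a Weierstrass polynomial vary is taken from Drinfeld [Dr]. Only (3) uses the preprint [WZ].

## 1. Notations and Preliminaries

**Notation 1.0.** Varieties are irreducible and quasi-projective over $\mathbb C$. We abbreviate local complete intersection to lci. A *Mori fibre space* is a projective morphism $f\colon X\to Y$ with $f_*\mathcal O_X=\mathcal O_Y$ and $\dim Y<\dim X$, such that $X$ is $\mathbb Q$-factorial and terminal, $-K_X$ is $f$-ample, and $\rho(X/Y)=1$.

A *divisorial valuation* on $X$ is $w=k\operatorname{ord}_E$, where $k$ is a positive integer and $E$ is a prime divisor over $X$. We put $A_X(w)=kA_X(E)$. The number $\operatorname{mld}(W;X)$ is the infimum of $A_X(E)$ over all $E$ with centre contained in $W$.

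Let $X$ be affine of dimension $n$, with Jacobian ideal $\operatorname{Jac}_X$. For a monic polynomial $p\in\mathbb C[t]$, let $X(p)$ be the space of $\mathbb C[t]/(p)$-valued points of $X$. We write $X[d]=X(t^d)$ for the space of jets, $X_\infty$ for the space of arcs, and $\tau_d$ for truncation modulo $t^d$. A *cylinder of level $d$* is the inverse image in $X_\infty$ of a constructible subset of $X[d]$. For $S\subset X_\infty$ we put
$$\operatorname{codim}S=\lim_{d\to\infty}\bigl(nd-\dim\overline{\tau_d(S)}\bigr).$$
For $w=k\operatorname{ord}_E$, consider the arcs on a resolution that have contact order $k$ with $E$ at a general point of $E$. The closure of their image in $X_\infty$ is denoted by $C_X(w)$. It is irreducible, and the order of a function along its general arc is given by $w$. $\square$

We use the following standard facts. For (a) and (b) see [DL, §4] and [EM, Proposition 4.1]. For (c) and (d) see [ELM] and [FEI, §§2–3], together with [EMY] for the comparison of Mather and ordinary discrepancies on an lci.

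**Theorem 1.1.** *Let $X$ be a normal affine variety of dimension $n$.*

*(a) The fibres of $\tau_{d+1}(X_\infty)\to\tau_d(X_\infty)$ have dimension at most $n$, so the sequence defining $\operatorname{codim}S$ is nondecreasing. Over a jet along which $\operatorname{Jac}_X$ has order less than $d$, the fibre has dimension exactly $n$.*

*(b) If $\operatorname{Jac}_X$ has order $j$ along $\varphi\in X[d]$ and $d>2j$, then $\varphi$ agrees with an arc modulo $t^{d-j}$.*

*(c) Let $S$ be a cylinder that contains no arc of $\operatorname{Sing}X$, and whose arcs have their origins in a proper closed subset of $X$. Then $S$ has finitely many irreducible components $S_i$. The order along the general arc of $S_i$ is a divisorial valuation $w_i$, and $S_i\subset C_X(w_i)$.*

*(d) If $X$ is an lci, then $\operatorname{codim}C_X(w)=A_X(w)+w(\operatorname{Jac}_X)$. If $X$ is smooth, then $C_X(w)$ is a cylinder.* $\square$

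**Lemma 1.2.** *Let $g\colon X\to V$ be a dominant morphism of affine varieties. Let $w$ be a divisorial valuation on $X$ whose restriction $u$ to $\mathbb C(V)$ is nontrivial. Then $u$ is divisorial, and $g$ maps $C_X(w)$ onto a dense subset of $C_V(u)$.*

*Proof.* Abhyankar's inequality for the extension $\mathbb C(X)/\mathbb C(V)$ shows that the residue field of $u$ has transcendence degree $m-1$, where $m=\dim V$. So $u$ is divisorial.

Write $w=k\operatorname{ord}_E$ and $u=k\epsilon\operatorname{ord}_G$. Choose smooth models $X'\to V'$ carrying $E$ and $G$. Then $E$ dominates $G$, and at a general point of $E$ the map is
$$(x_1,\dots,x_n)\mapsto(x_1^\epsilon,x_2,\dots,x_m)$$
in suitable analytic coordinates. An arc with contact order $k$ there maps to one with contact order $k\epsilon$. Every arc with contact order $k\epsilon$ at the image point arises in this way. $\square$

The next statement is a well-known consequence of the theorem of Graber, Harris and Starr [GHS] that a rationally connected fibration over a curve has a section.

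**Theorem 1.3.** *Let $f\colon X\to Y$ be a projective surjective morphism with rationally connected general fibres. For every prime divisor $E$ over $Y$ there is a prime divisor $E'$ over $X$ with $\operatorname{ord}_{E'}|_{\mathbb C(Y)}=\operatorname{ord}_E$.*

*Proof.* Take a birational model $f'\colon X'\to Y'$ of $f$ with $X',Y'$ smooth and projective, such that $E$ is a divisor on $Y'$. A general complete intersection curve $B\subset Y'$ meets $E$ transversally at a general point $p$ of $E$. By [GHS] the inclusion of $B$ lifts to $\sigma\colon B\to X'$.

The divisor $\sigma^*f'^*E$ has multiplicity one at $p$. Hence some component $E'$ of $f'^*E$ through $\sigma(p)$ has multiplicity one. It dominates $E$ because $p$ is general, and it has a centre on $X$ because $f$ is proper. $\square$

Theorem 1.3 gives no control of the discrepancy of $E'$. The following theorem supplies it and is the main step of the paper. It does not require properness.

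**Theorem 1.4.** *Let $f\colon X\to Y$ be a dominant morphism, where $X$ is a normal lci and $Y$ has canonical singularities. Let $w$ be a divisorial valuation on $X$ whose restriction $v$ to $\mathbb C(Y)$ is nontrivial. Then there is a divisorial valuation $w'$ on $X$ with*
$$w'|_{\mathbb C(Y)}=v\qquad\text{and}\qquad A_X(w')\le A_Y(v).$$

*Proof.* Put $n=\dim X$ and $m=\dim Y$. We shrink $Y$ and $X$ around the generic points of the centres of $v$ and $w$. Thus we may assume that $Y$ is affine, that $\mathcal O_Y(rK_Y)$ has a generator $\omega$ for some $r>0$, and that $X$ is defined by $c$ equations in $\mathbb A^{n+c}$. We regard functions on $Y$ as functions on $X$.

Choose a finite surjective morphism $\pi\colon Y\to\mathbb A^m$ and put $g=\pi\circ f$. Define $h\in\mathcal O(Y)$ by
$$\pi^*(dx_1\wedge\dots\wedge dx_m)^{\otimes r}=h\,\omega .$$
We may assume that
$$N:=v(h)>0 .$$
Indeed, let $p$ be a nonzero polynomial vanishing on the image of the centre of $v$. After a linear change of coordinates it is monic in $x_1$, and we compose $\pi$ with the finite map $(p^2,x_2,\dots,x_m)$.

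By purity of the branch locus, $\pi$ is étale where $h\ne0$. So $\operatorname{Sing}Y\subset\{h=0\}$, and $h^s\in\operatorname{Jac}_Y$ for some $s>0$. For every divisorial valuation $v_1$ on $Y$, the ramification formula (see the proof of [KM, 5.20]) gives
$$A_{\mathbb A^m}\bigl(v_1|_{\mathbb C(\mathbb A^m)}\bigr)=A_Y(v_1)+\frac{v_1(h)}r. \tag{$*$}$$
Let $u$ be the restriction of $v$ to $\mathbb C(\mathbb A^m)$.

**Claim 1.** *For every $\nu\ge1$ there is a closed cylinder $\Sigma_\nu\subset\mathbb A^m_\infty$ of codimension at least $1+\nu/r$ which contains $\pi\circ\gamma$ for all arcs $\gamma$ of $Y$ with $\operatorname{ord}_\gamma h=\nu$.*

*Proof.* By Theorem 1.1(c) these arcs lie in finitely many sets $C_Y(v_i)$ with $v_i(h)=\nu$. Let $\Sigma_\nu$ be the union of the sets $C_{\mathbb A^m}(v_i|_{\mathbb C(\mathbb A^m)})$. It contains the required arcs by Lemma 1.2. Since $Y$ is canonical, $A_Y(v_i)\ge1$. The bound now follows from $(*)$ and Theorem 1.1(d). $\square$

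Fix $\ell>N$ such that $\Sigma_1,\dots,\Sigma_N$ and $C_{\mathbb A^m}(u)$ are cylinders of level $\ell$.

We also fix functions by which we shall recognize $v$. The valuation $v$ is a multiple of some $\operatorname{ord}_E$. Choose an affine open subset $U$ of a resolution of $Y$ on which $E$ is a nonempty principal divisor. We can write
$$\mathcal O(U)=\mathcal O(Y)[a_1/a_0,\dots,a_k/a_0],\qquad E\cap U=\operatorname{div}(a_1/a_0),$$
with nonzero $a_i\in\mathcal O(Y)$. Note that $v(a_i)\ge v(a_0)$ for all $i$. As $\pi$ is finite, there is $a_{k+1}\in\mathcal O(Y)$ such that
$$P=a_0a_1\cdots a_ka_{k+1}$$
is a nonzero element of $\mathbb C[x_1,\dots,x_m]$.

Put $j_0=w(\operatorname{Jac}_X)$. Choose an integer
$$e>2sN+\ell+2j_0+v(P),$$
and put $d=eN$.

Let $M$ be the space of pairs $(q,\varphi)$ with the following properties:

- $q\in\mathbb C[t]$ is monic of degree $N$;
- $\varphi\in X(q^e)$;
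- $h\circ\varphi$ is divisible by $q$, and the quotient is prime to $q$.

Represent the coordinates of $\varphi$ by polynomials of degree less than $d$. Then $(q,\varphi)$ is a point of an affine space of dimension $N+(n+c)d$. The equations of $X$ impose $cd$ polynomial conditions, and divisibility by $q$ imposes $N$ more. The remaining condition is open. Therefore
$$\text{every irreducible component of $M$ has dimension at least $nd$.} \tag{$**$}$$
Define a morphism
$$\Psi\colon M\to\mathbb A^{N+md},\qquad (q,\varphi)\mapsto(q,g\circ\varphi),$$
where $g\circ\varphi\in\mathbb A^m(q^e)$.

**Claim 2.** $\dim\Psi(M)\le md-N/r$.

*Proof.* Let $(q,\varphi)\in M$, and write $q=\prod_{i=1}^\lambda(t-t_i)^{\nu_i}$ with distinct $t_i$. By the Chinese remainder theorem, $\varphi$ amounts to jets $\varphi_i\in X[e\nu_i]$ in the parameters $t-t_i$. By the definition of $M$, the function $h$ has order exactly $\nu_i$ along $\varphi_i$.

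Thus $\operatorname{Jac}_Y$ has order at most $sN$ along $f\circ\varphi_i$. By Theorem 1.1(b), $f\circ\varphi_i$ agrees with an arc of $Y$ modulo $t^\ell$. Since $\ell>N$, the order of $h$ along this arc is $\nu_i$. As $\Sigma_{\nu_i}$ has level $\ell$, we get
$$g\circ\varphi_i\in\tau_{e\nu_i}(\Sigma_{\nu_i}).$$
By Claim 1 this set has dimension at most $me\nu_i-1-\nu_i/r$.

The roots $t_i$ contribute $\lambda$ further parameters. So the part of $\Psi(M)$ belonging to a given partition $N=\sum\nu_i$ has dimension at most
$$\lambda+\sum_{i=1}^\lambda\Bigl(me\nu_i-1-\frac{\nu_i}r\Bigr)=md-\frac Nr .$$
There are only finitely many partitions. $\square$

We identify the part of $M$ over $q=t^N$ with the set of jets in $X[d]$ along which $h$ has order $N$. Let $\Lambda$ be the intersection of this set with the closure of $\tau_d(C_X(w))$. It is open and dense in that closure, because $w(h)=N$. Put $\Gamma=\tau_d(C_{\mathbb A^m}(u))$, a closed irreducible subset of $\mathbb A^m[d]$.

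**Claim 3.** *There is an irreducible locally closed set $\Lambda'\subset X[d]$ such that*
$$\Lambda\subset\Lambda',\qquad g(\Lambda')\subset\Gamma,\qquad\dim\Lambda'\ge nd-A_Y(v).$$

*Proof.* Let $Z$ be an irreducible component of $M$ containing $\Lambda$, and let $T$ be the closure of $\Psi(Z)$. We regard $\Gamma$ as lying over $q=t^N$. By Lemma 1.2, $\Psi(\Lambda)$ is dense in $\Gamma$, so $\Gamma\subset T$. By $(*)$ and Theorem 1.1(d),
$$\dim\Gamma=md-A_Y(v)-N/r .$$
Hence Claim 2 gives $\operatorname{codim}_T\Gamma\le A_Y(v)$.

Let $\Lambda'$ be an irreducible component of $Z\cap\Psi^{-1}(\Gamma)$ containing $\Lambda$. It lies over $q=t^N$ and dominates $\Gamma$. Apply the theorem on fibre dimensions [H, II, Exercise 3.22(a)] to the dominant morphism $Z\to T$. It gives
$$\operatorname{codim}_Z\Lambda'\le\operatorname{codim}_T\Gamma\le A_Y(v),$$
and we conclude by $(**)$. $\square$

Since $\Lambda\subset\Lambda'$, semicontinuity shows that each $a_i$, $0\le i\le k+1$, has order at most $v(a_i)$ along a general jet of $\Lambda'$. Since $g(\Lambda')\subset\Gamma$, their product $P$ has order at least $u(P)=\sum v(a_i)$, and this number is less than $d$. So all these inequalities are equalities. Let $\Lambda_0\subset\Lambda'$ be the dense open set on which
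$$\operatorname{ord}a_i=v(a_i)\quad\text{for all }i.$$
It contains the general jet of $\Lambda$.

Let $j\le j_0$ be the order of $\operatorname{Jac}_X$ along a general jet of $\Lambda'$. Let $\Lambda_1\subset\Lambda_0$ be the dense open set on which this order is attained. Put
$$\Lambda_2=\tau_{d-j}(\Lambda_1),\qquad S=\tau_{d-j}^{-1}(\Lambda_2)\subset X_\infty .$$

**Claim 4.** *The cylinder $S$ has an irreducible component $S_1$ such that $\tau_{d-j}(S_1)$ is dense in $\Lambda_2$ and the associated valuation $w'$ satisfies $A_X(w')\le A_Y(v)$.*

*Proof.* By Theorem 1.1(b) every jet of $\Lambda_2$ is the truncation of an arc $\gamma$. Along $\gamma$ the ideal $\operatorname{Jac}_X$ has order $j$. So $\gamma^*\Omega_X$ is the sum of a free module of rank $n$ and a torsion module of length $j$.

Two points of $X[d]$ over $\tau_{d-j}(\gamma)$ differ by an element of
$$\operatorname{Hom}\bigl(\gamma^*\Omega_X,\ (t^{d-j})/(t^d)\bigr),$$
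and this space has dimension $(n+1)j$. Hence $\dim\Lambda_2\ge\dim\Lambda'-(n+1)j$. By Theorem 1.1(a) and Claim 3,
$$\operatorname{codim}S=n(d-j)-\dim\Lambda_2\le A_Y(v)+j .$$

The arcs of $S$ have their origins in $\{h=0\}$, so Theorem 1.1(c) applies. Choose a component $S_1$ with $\operatorname{codim}S_1=\operatorname{codim}S$. By Theorem 1.1(a),
$$n(d-j)-\dim\overline{\tau_{d-j}(S_1)}\le\operatorname{codim}S_1=n(d-j)-\dim\Lambda_2 .$$
Thus $\tau_{d-j}(S_1)$ is dense in the irreducible set $\Lambda_2$. The valuation $w'$ of $S_1$ has $w'(\operatorname{Jac}_X)=j$. By Theorem 1.1(c) and (d),
$$A_X(w')+j=\operatorname{codim}C_X(w')\le\operatorname{codim}S_1\le A_Y(v)+j .\qquad\square$$

It remains to show that $v'=w'|_{\mathbb C(Y)}$ equals $v$. Embed $U$ in $Y\times\mathbb A^k$ by the functions $a_i/a_0$. For $\varphi\in\Lambda_0$, let $c_i(\varphi)$ be the coefficient of $t^{v(a_0)}$ in $a_i\circ\varphi$. Define a morphism
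$$\theta\colon\Lambda_0\to Y\times\mathbb A^k,\qquad\theta(\varphi)=\Bigl(f(\varphi(0)),\frac{c_1(\varphi)}{c_0(\varphi)},\dots,\frac{c_k(\varphi)}{c_0(\varphi)}\Bigr).$$
The point $\theta(\varphi)$ depends only on $\tau_{d-j}(\varphi)$. If an arc $\gamma$ agrees with $\varphi$ modulo $t^{d-j}$, then $f\circ\gamma$ lifts to $U$, and the origin of the lift is $\theta(\varphi)$.

Apply this to the arcs of $S_1$. By the density in Claim 4, the valuation $v'$ has a centre on $U$, and this centre is the closure of $\theta(\Lambda_0)$. Apply it next to the general arcs of $C_X(w)$. We find that the same closure contains the centre $E\cap U$ of $v$.

On the other hand $v'(a_1/a_0)=v(a_1/a_0)>0$, so the centre of $v'$ is contained in $E\cap U$. The centre is therefore $E\cap U$, and $v'$ is a multiple of $\operatorname{ord}_E$. As $v$ and $v'$ agree on $a_1/a_0$, we have $v'=v$. $\square$

Finally we record what is known about fourfolds.

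**Theorem 1.5** ([Kac, Theorems 0.5–0.7 and Proposition 2.2], [AW2, 4.11 and 5.9.6], [WZ, Theorem 1.3 and Table 1]). *Let $f\colon X\to Y$ be a Mori fibre space from a smooth projective fourfold to a threefold. Then $-K_X$ is $f$-free. Let $y\in Y$ and $F=f^{-1}(y)_{\rm red}$. One of the following holds.*

*(i) $Y$ is smooth at $y$, and $F$ is not the surface in (ii).*

*(ii) $F$ consists of two planes meeting at a point, and $y$ is an ordinary double point.*

*(iii) $F$, polarized by $-K_X$, is the union of a plane and a quadric cone along a line, or a chain of three planes joined along two distinct lines. Moreover $\operatorname{Ext}^i_X(\mathcal O_F,\mathcal O_F)=0$ for all $i>0$.* $\square$

## 2. Proof of the Main Theorem

*Proof of (1).* By Theorem 1.3, $\operatorname{ord}_E$ is the restriction of a divisorial valuation on $X$. By Theorem 1.4 it is the restriction of some $w'=k\operatorname{ord}_{E'}$ with $A_X(w')\le A_Y(E)$. Since $\operatorname{ord}_E$ takes the value 1, we have $k=1$. $\square$

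*Proof of (2).* We note that the general fibres of a Mori fibre space are always rationally connected [Z]. The following claim is standard, and we include the argument.

**Claim.** *$Y$ is factorial and canonical, and $f$ maps no divisor onto a set of codimension at least 2.*

*Proof.* First, $X$ is factorial. Indeed, a Weil divisor $G$ on $X$ is $\mathbb Q$-Cartier, and its local index one cover is étale over the smooth locus. As $X$ is terminal, $\operatorname{Sing}X$ has codimension at least 3. By purity for complete intersections [SGA2, X, 3.4] the cover is étale, so $G$ is Cartier.

Let $G$ be a prime divisor on $X$ with $f(G)\ne Y$. It misses a general fibre, so it is numerically trivial over $Y$ because $\rho(X/Y)=1$. By the contraction theorem [KM, 3.25], $\mathcal O_X(G)$ is the pull-back of a line bundle. Its canonical section descends, so $G=f^*G_Y$ for an effective Cartier divisor $G_Y$. Since $G$ is reduced and irreducible, so is $G_Y$.

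Thus $f(G)$ is a Cartier prime divisor. Every prime divisor of $Y$ is of this form, so $Y$ is factorial. It has rational singularities [AW1, 1.2], and therefore it is canonical [KM, 5.24]. $\square$

Let $E$ be a prime divisor over $Y$, and take $E'$ as in (1). The centre of $E'$ maps onto the centre of $E$. This gives $\operatorname{mld}(W;Y)\ge\operatorname{mld}(f^{-1}(W);X)$.

If $E$ is exceptional over $Y$, then $E'$ is exceptional over $X$ by the Claim. Hence
$$A_Y(E)\ge A_X(E')>1,$$
and $Y$ is terminal. If $X$ is smooth, then $A_X(E')$ is at least the codimension of the centre of $E'$, which gives the last assertion. $\square$

*Proof of (3).* We have to show that $Y$ is smooth at $y$ in case (iii) of Theorem 1.5. Suppose that it is singular. We shall construct a nonzero section of the normal sheaf of $F$.

By (2), $y$ is a Gorenstein terminal point. By Markushevich [Ma] there is a divisor $E$ with centre $y$ and $A_Y(E)=2$. The divisor $E'$ given by (1) has its centre in the surface $F$, and $A_X(E')\le2$. Since $X$ is smooth, $E'$ must be the exceptional divisor of the blow-up of the generic point of a component $F_1$ of $F$. Thus
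$$\operatorname{ord}_E(a)=\operatorname{mult}_{F_1}(f^*a)\qquad\text{for all }a\in\mathcal O_{Y,y}. \tag{$\dagger$}$$

From now on $Y$ is a small affine neighbourhood of $y$. Put $L=\mathcal O_X(-K_X)$.

**Claim 1.** *$F$ is Cohen–Macaulay, it is an lci outside a finite set, and $\omega_F\otimes L^2$ is globally generated.*

*Proof.* We have $H^1(X,\mathcal O_X)=H^2(X,L^{-1})=0$ by [AW2, 1.2], and the fibres of $f$ have dimension at most 2. So the ample and free bundle $L$ is $f$-very ample, by Castelnuovo–Mumford regularity. It embeds $F$ as a surface of degree 3 which is connected in codimension one.

The group $H^2(F,L^{-1})$ is a quotient of $H^2(X,L^{-1})$, so it vanishes. Hence $F$ is not a cubic surface in $\mathbb P^3$, and it has minimal degree in $\mathbb P^4$. Such a surface is arithmetically Cohen–Macaulay [X], with resolution
$$0\to\mathcal O(-3)^2\to\mathcal O(-2)^3\to\mathcal O\to\mathcal O_F\to0 .$$
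Dualizing gives a surjection $\mathcal O^2\to\omega_F(2)$. A general hyperplane section is a chain of smooth rational curves of arithmetic genus 0, so it is nodal. Therefore $F$ is an lci outside a finite set. $\square$

We now cut by a general anticanonical divisor to obtain a crepant contraction of a threefold, as in [Ta] and [AW2]. The double cover below is the one studied in [AW2, 5.9] and [WZ, §4.1].

Let $D\in|L|$ be general. Then $D$ is smooth and $K_D\sim0$. The curve $C=D\cap F$ is reduced and connected, and it lies in the lci locus $F^\circ$ of $F$. After shrinking $Y$, the variety $D$ is irreducible.

In the Stein factorization $D\to D_0\to Y$, the first map is crepant birational and the second has degree 2. Since $Y$ is factorial, we may write
$$\mathcal O(D_0)=\mathcal O(Y)[z]/(z^2-b)$$
after shrinking again. Then $K_D$ is the crepant pull-back of $K_Y+\frac12\operatorname{div}b$. As $C$ is connected, $b(y)=0$ and $z$ vanishes on $C$.

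**Claim 2.** $\operatorname{ord}_E(b)=1$.

*Proof.* Put $\beta=\operatorname{ord}_E(b)\ge1$. Let $\tilde E$ be a divisor over $D$ lying above $E$. Its ramification index $\epsilon$ is 1 if $\beta$ is even and 2 if $\beta$ is odd. Its centre on the smooth threefold $D$ is contained in the curve $C$. Hence
$$2\le A_D(\tilde E)=\epsilon\Bigl(2-\frac\beta2\Bigr),$$
which forces $\beta=1$. $\square$

Let $I$ be the ideal of $F$ in $X$, and let $\sigma$ be the class of $f^*b$ in $I/I^2$. By $(\dagger)$ and Claim 2, $\sigma$ is nonzero at the generic point of $F_1$.

On $F^\circ$ the sheaf $I/I^2$ is a vector bundle $V$ of rank 2, and $V|_C$ is the conormal bundle of $C$ in $D$. Since $f^*b|_D=z^2$ and $C$ is reduced, $\sigma|_C=0$. So $\sigma$ comes from a section $\sigma'$ of $V\otimes L^{-1}$ on $F^\circ$.

By adjunction $\det V^\vee=\omega_F\otimes L$ on $F^\circ$. As $V$ has rank 2,
$$V^\vee\simeq(V\otimes L^{-1})\otimes(\omega_F\otimes L^2).$$
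By Claim 1 there is a section of $\omega_F\otimes L^2$ which is nonzero at the generic point of $F_1$. Its product with $\sigma'$ is a nonzero section of $V^\vee$ on $F^\circ$.

Since $F$ is Cohen–Macaulay and $F\setminus F^\circ$ is finite, this section extends to a nonzero element of $\operatorname{Hom}(I,\mathcal O_F)$. But $\operatorname{Hom}(I,\mathcal O_F)$ injects into $\operatorname{Ext}^1_X(\mathcal O_F,\mathcal O_F)$, which is zero by Theorem 1.5. This is a contradiction. $\square$

**Remarks and Examples.**

(1) *Other fibrations.* Let $X$ be smooth, and let $f\colon X\to Y$ be as in the Main Theorem. Assume only that $K_Y$ is $\mathbb Q$-Cartier and that $f$ maps no divisor onto a set of codimension at least 2. Then $Y$ is still terminal, and the inequalities of part (2) hold.

By the proof above it suffices to see that $Y$ is canonical. Let $\omega$ be a local generator of $\mathcal O_Y(rK_Y)$, and put $m=\dim Y$. The pull-back of $\omega$ is a section of $(\Omega^m_X)^{\otimes r}$ which is regular in codimension one, hence regular. For $E$ and $E'$ as in Theorem 1.3, the map between smooth models is smooth at the generic point of $E'$. So $\omega$ has no pole along $E$.

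(2) *Threefold bases.* Let $f\colon X\to Y$ be a Mori fibre space with $X$ smooth of any dimension $n$ and $\dim Y=3$. Then $Y$ is Gorenstein and terminal, so it has only isolated cDV points. The argument for $(\dagger)$ shows more. The fibre over a singular point $y$ has at least as many components of dimension $n-2$ as there are divisors of discrepancy one with centre $y$.

(3) *The inequality is sharp.* Take a general web $\Pi\simeq\mathbb P^3$ of quadric surfaces, and put
$$X=\{(l,Q)\in\operatorname{Gr}(2,4)\times\Pi:\ l\subset Q\}.$$
This is a smooth Fano fourfold of Picard number 2. The Stein factorization of $X\to\Pi$ is a Mori fibre space over the Artin–Mumford double solid $Y$ (see [Be]). The fibre over each of the ten nodes consists of two planes meeting at a point. Both sides of the inequality in part (2) equal 2 there. Products with smooth varieties give equality at singular points in every dimension $n\ge4$.

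(4) *The lci hypothesis cannot be weakened to Gorenstein.* Let $\mu_2$ act on $\mathbb P^3\times\mathbb A^2$ with signs $(+,+,-,-;-,-)$. The quotient $X$ is singular along two curves, with transversal type $\frac12(1,1,1,1)$. So it is $\mathbb Q$-factorial, Gorenstein and terminal. It is a Mori fibre space over $\mathbb A^2/\mu_2$, which is not terminal.

(5) *Rational connectedness is needed.* In (4), replace $\mathbb P^3$ by an elliptic curve on which $\mu_2$ acts by a translation of order 2. The quotient is smooth and equidimensional over $\mathbb A^2/\mu_2$. $\square$

**Question.** Let $X\to Y$ be a Mori fibre space with $X$ smooth, $\dim X\ge5$ and $\dim Y=3$. Can $Y$ have a cDV point other than an ordinary double point?

## References

[AB] V. Alexeev and A. Borisov, *On the log discrepancies in toric Mori contractions*, arXiv:1208.3271.

[AW1] M. Andreatta and J. A. Wiśniewski, *A view on contractions of higher dimensional varieties*, Proc. Sympos. Pure Math. 62, Part 1 (1997).

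[AW2] M. Andreatta and J. A. Wiśniewski, *On contractions of smooth varieties*, J. Algebraic Geom. 7 (1998).

[Be] A. Beauville, *The Lüroth problem*, Lecture Notes in Math. 2172, Springer, 2016.

[Bi] C. Birkar, *Singularities on Fano fibrations and beyond*, arXiv:2305.18770.

[Cu] S. D. Cutkosky, *Elementary contractions of Gorenstein threefolds*, Math. Ann. 280 (1988).

[DL] J. Denef and F. Loeser, *Germs of arcs on singular algebraic varieties and motivic integration*, Invent. Math. 135 (1999).

[Dr] V. Drinfeld, *On the Grinberg–Kazhdan formal arc theorem*, arXiv:math/0203263.

[ELM] L. Ein, R. Lazarsfeld and M. Mustață, *Contact loci in arc spaces*, Compos. Math. 140 (2004).

[EM] L. Ein and M. Mustață, *Jet schemes and singularities*, Proc. Sympos. Pure Math. 80, Part 2 (2009).

[EMY] L. Ein, M. Mustață and T. Yasuda, *Jet schemes, log discrepancies and inversion of adjunction*, Invent. Math. 153 (2003).

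[FEI] T. de Fernex, L. Ein and S. Ishii, *Divisorial valuations via arcs*, Publ. RIMS 44 (2008).

[GHS] T. Graber, J. Harris and J. Starr, *Families of rationally connected varieties*, J. Amer. Math. Soc. 16 (2003).

[H] R. Hartshorne, *Algebraic Geometry*, Springer, 1977.

[HJL] J. Han, C. Jiang and Y. Luo, *Shokurov's conjecture on conic bundles with canonical singularities*, Forum Math. Sigma 10 (2022).

[Kac] Y. Kachi, *Extremal contractions from 4-dimensional manifolds to 3-folds*, Ann. Scuola Norm. Sup. Pisa 24 (1997).

[KM] J. Kollár and S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge Univ. Press, 1998.

[L] *Local structure of finite morphisms from smooth varieties*, preprint, arXiv:2612.27890.

[Ma] D. Markushevich, *Minimal discrepancy for a terminal cDV singularity is 1*, J. Math. Sci. Univ. Tokyo 3 (1996).

[Mo] S. Mori, *Threefolds whose canonical bundles are not numerically effective*, Ann. of Math. 116 (1982).

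[MP] S. Mori and Yu. Prokhorov, *On $\mathbb Q$-conic bundles*, Publ. RIMS 44 (2008).

[SGA2] A. Grothendieck, *Cohomologie locale des faisceaux cohérents et théorèmes de Lefschetz locaux et globaux*, North-Holland, 1968.

[Ta] H. Takagi, *Classification of extremal contractions from smooth fourfolds of (3,1)-type*, Proc. Amer. Math. Soc. 127 (1999).

[WZ] D. Wu and N. Zhang, *Indecomposability of derived categories and nef canonical divisors in dimensions three and four*, arXiv:2610.39838.

[X] S. Xambó, *On projective varieties of minimal degree*, Collect. Math. 32 (1981).

[Z] Q. Zhang, *Rational connectedness of log $\mathbb Q$-Fano varieties*, J. Reine Angew. Math. 590 (2006).
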